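\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Step}[1]{\medskip\noindent\underline{\textsf{Step #1}}:}

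\begin{document}

\title{Finite \'etale quasi-sections in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth projective surjective morphism to an affine scheme of positive characteristic has a section over a finite \'etale cover of the base. This answers a question of Gabber, Liu and Lorenzini for all such bases. The proof applies to $p$-adic affinoid bases as well. We first construct a finite flat quasi-section whose cotangent complex vanishes in $K_0$. We then make it \'etale one equation at a time, using a statement about relative curves.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{quasi-section} of a morphism $X\to S$ is an $S$-morphism $T\to X$ with $T\to S$ surjective. It is called finite, \'etale, etc.\ if $T\to S$ has that property. A smooth surjective morphism always has an \'etale quasi-section \cite[17.16.3]{ega}. If the morphism is also projective and $S$ is affine, then it has a finite flat quasi-section, by a theorem of Gabber, Liu and Lorenzini \cite[6.3]{gll}. In \cite[Remark 6.7]{gll} they ask whether it has one which is both finite and \'etale. They record two cases in which the answer is known. It is positive for smooth affine curves over finite fields, by a theorem of Tamagawa \cite{tam}, and it is negative for $\Spec\ZZ$, by examples of Buzzard.

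In this paper we settle the question for every affine base of positive characteristic.

\begin{theorem}\label{main}
Let $p$ be a prime and let $S$ be an affine scheme over $\FF_p$. Let $X\to S$ be smooth, projective and surjective. Then there exist a finite \'etale surjective morphism $S'\to S$ and an $S$-morphism $S'\to X$.
\end{theorem}

No assumption is made on the dimension, the singularities or the residue fields of $S$, and $S$ need not be noetherian. We will prove a more general statement. Write $\rad(A_0)$ for the Jacobson radical of a ring $A_0$. Recall that a morphism is \emph{syntomic} if it is flat and locally of finite presentation, and its fibres are local complete intersections.

\begin{definition}\label{W}
A ring $A$ satisfies \emph{condition} (W) if $A=A_0[1/\pi]$ for a ring $A_0$ and an element $\pi\in A_0$ such that $\pi\cdot\rad(A_0)$ contains the image of some integer $\ell\geq1$.
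\end{definition}

\begin{theorem}\label{general}
Let $A$ be a ring satisfying {\rm (W)}, let $S=\Spec A$, and let $X$ be a smooth quasi-projective $S$-scheme.
\begin{enumerate}
\item $X\to S$ has a finite \'etale quasi-section if and only if it has a finite syntomic quasi-section.
\item If $X\to S$ is projective and surjective, then it has a finite \'etale quasi-section.
\end{enumerate}
\end{theorem}

\begin{remark}\label{examplesW}
If $p\in\rad(A)$, then $A$ satisfies (W) with $\pi=1$ and $\ell=p$. This covers $\FF_p$-algebras and $p$-adically complete rings. If $p\in\rad(A_0)$, then $A_0[1/p]$ satisfies (W) with $\pi=p$ and $\ell=p^2$. Affinoid algebras over a non-archimedean field of residue characteristic $p$ also satisfy (W). For these, take $A_0$ to be a ring of definition, $\pi$ a pseudo-uniformizer and $\ell$ a high power of $p$.
\end{remark}

\begin{remark}\label{sharp}
Theorem \ref{main} fails for affine schemes over $\mathbb C$, and for non-affine schemes over $\FF_p$. As in \cite{tam}, we do not require a quasi-section to be an immersion. If one insists on a closed subscheme of $X$, which is the general convention of \cite{gll}, then the answer to the question is negative in every odd characteristic. These three assertions are proved in Example \ref{counter}. Our method gives no information over rings of integers of number fields.
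\end{remark}

Tamagawa's theorem is an unramified version of the local-global principle of Rumely \cite{rum} and Moret-Bailly \cite{mb}. That principle depends on Picard groups being torsion, which fails for almost all the bases considered here. The construction of \cite{gll} works over any affine base, but it gives \'etaleness only near a finite set of points. To remove the remaining ramification we use the fact that adding a $p$-th power to a function does not change its differential, while adding a high power can make a map finite. This device was used by Kedlaya \cite{ked} and Achinger \cite[5.2.1]{ach} to construct finite \'etale maps to affine space. Hogadi and Kulkarni \cite{hk} use it inside an induction on the dimension, and it underlies the superseparable polynomials of \cite{tam}.

The device needs global equations and global \'etale coordinates, and there are two obstacles to finding them. The first lies in $K_0$: the cotangent complex of a finite syntomic quasi-section need not have trivial class. In section \ref{sec:framed} we show that this class can be cancelled by a further cover, over any ring. The outcome is a framed correspondence in the sense of Voevodsky (see \cite{gp}, and \cite{ehksy} for the link with the cotangent complex). The second obstacle is that the equations of a framed correspondence exist only on an \'etale neighbourhood of its support, so they do not define a finite map. We avoid this by changing one equation at a time, which requires a finite map only on a relative curve. This reduction is made in section \ref{sec:induction}, and the finite map is constructed in section \ref{sec:curves}.

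Section \ref{sec:applications} contains some consequences. Over a ring satisfying (W), every vector bundle becomes a sum of line bundles on a finite \'etale cover. We also obtain a short proof of Achinger's theorem that affine $\FF_p$-schemes are $K(\pi,1)$. Finally, a smooth affine variety over an algebraically closed field of characteristic $p$ has a finite \'etale cover in common with affine space exactly when its Chern classes are torsion.

\section{Reduction to framed data}\label{sec:framed}

This section leads up to Lemma \ref{redframed}, which replaces the scheme $X$ of Theorem \ref{general} by an \'etale scheme over $\A^m_S$ carrying $m$ equations for a finite quasi-section. Condition (W) is not used here.

\begin{notation}\label{notation}
Throughout the paper $A$ is a ring and $S=\Spec A$.
\begin{enumerate}
\item $V(f_1,\dots,f_r)$ is the zero scheme of functions or sections $f_i$, and $U_g$ is the open subset of $U$ on which $g$ is invertible.
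\item A \emph{cover} of a ring $B$ is a finite, syntomic, faithfully flat $B$-algebra. Covers are stable under composition and base change.
\item For a cover $B'$ of $B$ we put $\kappa(B'/B)=-[L_{B'/B}]\in K_0(B')$, where $L_{B'/B}$ is the cotangent complex. If $\Spec B'$ is a closed subscheme of a smooth $B$-scheme $P$, with ideal $I$, then $I/I^2$ is a finite projective $B'$-module and
$$\kappa(B'/B)=[I/I^2]-[\Omega_{P/B}\otimes B'].$$
This class has rank $0$.
\item A class in $K_0$ and its pullbacks are denoted by the same symbol. The class $\kappa$ commutes with base change. The transitivity triangle \cite[II.2.1]{ill} gives $\kappa(B''/B)=\kappa(B''/B')+\kappa(B'/B)$ for a tower of covers.
\end{enumerate}
\end{notation}

We begin with a form of \cite[6.3]{gll} that records the conormal bundle.

\begin{lemma}\label{ci}
Let $B$ be a ring. Let $Y\to\Spec B$ be smooth, projective and surjective, of pure relative dimension $n$, and let $\sO(1)$ be very ample on $Y$. Then there is a closed subscheme $\Spec B'\subset Y$ such that $B'$ is a cover of $B$ and the conormal bundle is $\bigoplus_{i=1}^n\sO(-d_i)\otimes B'$ for some integers $d_i$.
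\end{lemma}

\begin{proof}
We use the following case of the avoidance lemma \cite[Theorem 5.1]{gll}. If $W\subset Y$ is a finitely presented closed subscheme, then for $d\gg0$ there is a section of $\sO(d)$ on $Y$ whose zero locus contains no positive-dimensional irreducible component of any fibre of $W\to\Spec B$.

Applying this $n$ times, we find sections $f_i$ of $\sO(d_i)$ such that all fibres of $V(f_1,\dots,f_i)$ have pure dimension $n-i$. These fibres are non-empty because $\sO(1)$ is ample. The scheme $V(f_1,\dots,f_n)$ is proper and quasi-finite, hence finite. It is cut out by $n$ equations in a smooth scheme of relative dimension $n$ and has zero-dimensional fibres. It is therefore syntomic, and the $f_i$ form a basis of its conormal bundle \cite[Tag 00SW]{stacks}.
\end{proof}

The next lemma produces covers with prescribed $\kappa$ by adjoining nilpotents. The hypothesis on the $L_i$ is what allows us to change signs.

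\begin{lemma}\label{gamma}
Let $L_1,\dots,L_n$ be invertible modules over a ring $B$ such that $L_1\oplus\dots\oplus L_n$ is free. For $\lambda\in\ZZ^n$ put $L^\lambda=\bigotimes_iL_i^{\otimes\lambda_i}$. Let $\gamma\in K_0(B)$ be an integral linear combination of the classes $[L^\lambda]-1$. Then $B$ has a cover $B'$ with $\kappa(B'/B)=\gamma$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset K_0(B)$ be the set of finite sums of classes
$$[L^{k\lambda}]-[L^\lambda],\qquad \lambda\in\ZZ^n,\quad k\geq1.$$

\Step{1} Every element of $\Gamma$ is of the form $\kappa(B'/B)$. Indeed, let $M$ be an invertible module and $k\geq 1$. The algebra $\Sym_B(M)/(M^{\otimes k})$ is locally isomorphic to $B[t]/(t^k)$, so it is a cover. Its embedding in $\Spec\Sym_B(M)$ shows that its class $\kappa$ is $[M^{\otimes k}]-[M]$. Tensor products of such covers realize all of $\Gamma$, by \ref{notation}(4).

\Step{2} $\Gamma$ is a group. Taking exterior powers of the free module $\bigoplus L_i$, we see that the $j$-th elementary symmetric function of $[L_1],\dots,[L_n]$ equals $\binom nj$. This is also its value at $(1,\dots,1)$. The ring of symmetric Laurent polynomials over $\ZZ$ is generated by the elementary symmetric functions and the inverse of the $n$-th one. So every symmetric Laurent polynomial takes the same value at $([L_1],\dots,[L_n])$ as at $(1,\dots,1)$. In particular
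$$\sum_{\sigma\in \mathfrak S_n}\big([L^{k\sigma\lambda}]-[L^{\sigma\lambda}]\big)=0 .$$
The negative of the term with $\sigma=1$ is the sum of the other terms, and so lies in $\Gamma$.

\Step{3} $\Gamma$ contains $[M]-1$ for $M=L^\lambda$. Choose a surjection $B^r\to M$ with $r\geq1$. The Koszul complex of $B^r\otimes M^{-1}\to B$ is exact, which gives $(1-[M])^r=0$. Since $\sum_{k=0}^r(-1)^k\binom rk=0$, this relation can be written as
$$[M]-1=\sum_{k=1}^r(-1)^k\binom rk\big([M^{\otimes k}]-[M]\big).$$
The right hand side is in $\Gamma$ by Step 2. Thus $\gamma\in\Gamma$, and Step 1 applies.
\end{proof}

\begin{lemma}\label{killkappa}
Every cover $B$ of $A$ has a cover $B'$ with $\kappa(B'/A)=0$.
\end{lemma}

\begin{proof}
Write $B=A[x_1,\dots,x_r]/I$ with $r\geq1$. The module $N=I/I^2$ is projective of rank $r$, and $\kappa(B/A)=[N]-r$. Choose $N'$ with $N\oplus N'\cong B^n$ and $n>r$. Let $Y$ be the product over $B$ of the schemes of complete flags of $N$ and of $N'$. Let $L_1,\dots,L_r$ and $L_{r+1},\dots,L_n$ be the successive quotients of the two universal flags.

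The sheaf $\Omega_{Y/B}$ has a filtration with quotients of the form $L_i\otimes L_j^{-1}$. The Pl\"ucker and Segre embeddings give a very ample sheaf on $Y$ which is a monomial in the $L_i$. Use this sheaf in Lemma \ref{ci} to obtain a cover $B_1$ of $B$ with $\Spec B_1\subset Y$. Since $\Spec B_1$ is affine, the flags split over it, and so $L_1\oplus\dots\oplus L_n$ becomes free. Moreover
$$\kappa(B_1/A)=\Big(\sum_{i=1}^r[L_i]-r\Big)+\Big(\sum_i[\sO(-d_i)]-[\Omega_{Y/B}]\Big)$$
is an integral combination of monomials $[L^\lambda]$. It has rank $0$, so it is a combination of the classes $[L^\lambda]-1$. By Lemma \ref{gamma}, $B_1$ has a cover $B'$ with $\kappa(B'/B_1)=-\kappa(B_1/A)$. Then $\kappa(B'/A)=0$.
\end{proof}

\begin{definition}\label{framed}
A \emph{framed datum of level $m\geq0$} over $S$ is a triple $(U,u,\varphi)$, where
\begin{enumerate}
\item $U$ is an affine $S$-scheme,
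\item $u=(u_1,\dots,u_m):U\to\A^m_S$ is an \'etale $S$-morphism,
\item $\varphi=(\varphi_1,\dots,\varphi_m)$ is a sequence in $\sO(U)$ such that $Z=V(\varphi_1,\dots,\varphi_m)$ is finite and surjective over $S$.
\end{enumerate}
We call $Z$ the \emph{support} of the datum.
\end{definition}

Note that a framed datum of level $0$ is the same thing as a finite \'etale surjective morphism $U\to S$.

\begin{lemma}\label{redframed}
Let $X$ be a smooth quasi-projective $S$-scheme with a finite syntomic quasi-section $T\to X$. Then there exist a framed datum $(U,u,\varphi)$ over $S$ and an $S$-morphism $U\to X$.
\end{lemma}

\begin{proof}
By the Jouanolou--Thomason device \cite[4.4]{wei}, there is a torsor $J\to X$ under a vector bundle such that $J$ is affine. As $T$ is affine, $T\to X$ lifts to $J$. We may therefore assume that $X$ is affine. Write $T=\Spec B$. By Lemma \ref{killkappa} we may also assume that $\kappa(B/A)=0$.

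Write $B=A[x_1,\dots,x_m]/I$. The ideal $I$ is finitely generated, and $I/I^2$ is stably free of rank $m$. Adding a variable that maps to $0$ in $B$ adds a free summand to $I/I^2$. So we may assume that $I/I^2$ is free. Let $\varphi_1,\dots,\varphi_m\in I$ lift a basis. By Nakayama's lemma there is $h\in1+I$ such that the $\varphi_i$ generate $I$ in the ring $R_0=A[x_1,\dots,x_m][1/h]$. Thus $R_0/(\varphi)=B$.

The smooth $R_0$-algebra $R_0\otimes_A\sO(X)$ has an $R_0$-homomorphism to $R_0/(\varphi)$. Such a homomorphism lifts to an \'etale neighbourhood \cite[Tag 07M7]{stacks}: there are an \'etale $R_0$-algebra $R$ with $R/(\varphi)=R_0/(\varphi)$ and an $R_0$-homomorphism $R_0\otimes_A\sO(X)\to R$. Take $U=\Spec R$ and $u_i=x_i$.
\end{proof}

\section{Reduction to relative curves}\label{sec:induction}

By Lemma \ref{redframed}, it remains to pass from a framed datum of level $m$ to one of level $0$. We now show how to lower the level by one, provided that a certain relative curve is finite over the affine line (Lemma \ref{lower}). This is the only place where condition (W) enters.

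\begin{definition}\label{prepared}
Let $(U,u,\varphi)$ be a framed datum of level $m\geq1$. Its \emph{curve} is the closed subscheme $C=V(\varphi_1,\dots,\varphi_{m-1})$ of $U$. The datum is \emph{prepared} if there is a finite $S$-morphism $C\to\A^1_S$.
\end{definition}

We need the substitution from Nagata's proof of Noether normalization. As in \cite[5.2.1]{ach} and \cite[\S2]{hk}, we will choose the exponent so that the derivative stays under control.

\begin{lemma}\label{nagata}
Let $D$ be a ring, $R$ a $D$-algebra, and $w,a\in R$. Assume that $a$ is integral over $D[w]$. Then $w$ is integral over $D[w^q+a]$ for every sufficiently large integer $q$.
\end{lemma}

\begin{proof}
Choose an equation $a^r+\sum_{i=1}^rc_i(w)a^{r-i}=0$ with $r\geq1$ and $c_i\in D[t]$. Let $q\geq 1$ exceed the degrees of all the $c_i$, and put $F=w^q+a$. Then
$$(F-w^q)^r+\sum_{i=1}^rc_i(w)(F-w^q)^{r-i}=0.$$
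As a polynomial in $w$ over $D[F]$, the left side has leading term $(-1)^rw^{qr}$.
\end{proof}

\begin{lemma}\label{lower}
Assume that $A$ satisfies {\rm (W)}. Let $(U,u,\varphi)$ be a prepared framed datum of level $m\geq1$ over $S$. Then there is an affine locally closed subscheme $U'\subset U$ such that
$$\big(U',(u_1,\dots,u_{m-1}),(\varphi_1,\dots,\varphi_{m-1})\big)$$
is a framed datum of level $m-1$.
\end{lemma}

\begin{proof}
Let $A_0,\pi,\ell$ be as in Definition \ref{W}. Let $C$ be the curve of the datum and $R=\sO(C)$. Choose $w\in\sO(U)$ whose restriction to $C$ is a finite morphism to $\A^1_S$. The forms $du_1,\dots,du_m$ are a basis of $\Omega_{U/S}$, and we let $\partial$ be the derivation $\partial/\partial u_m$ of $\sO(U)$. We use the same letters for functions on $U$ and for their images in $R$.

\Step{1} We choose a new equation. Every element of $R$ is integral over $A[w]$, and $A=A_0[1/\pi]$. So there is $N\geq0$ such that
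$$a=\pi^Nu_m\qquad\text{and}\qquad b=\pi^N\partial w,$$
as elements of $R$, are integral over $A_0[w]$. Let $q$ be a large multiple of $\ell^{2N+1}$, and put
$$F=w^q+\pi^Nu_m\in\sO(U).$$
By Lemma \ref{nagata}, the element $w\in R$ is integral over $A_0[F]$. It follows that
\begin{enumerate}
\item[(i)] $R$ is finite over $A[F]$,
\item[(ii)] the subring $R_0=A_0[w,a,b]$ of $R$ is finite over $A_0[F]$.
\end{enumerate}

\Step{2} We claim that $Z'=\Spec R/(F)$ is finite and surjective over $S$. It is finite by (i). Let $s\in S$. The fibre $C_s$ contains the fibre of the support, so it is non-empty. It is cut out by $m-1$ equations in $U_s$, which has pure dimension $m$. Hence $\dim C_s\geq1$. The finite morphism $F:C_s\to\A^1_s$ is therefore surjective, and $Z'_s$ is non-empty.

\Step{3} We claim that $\partial F$ is invertible on $Z'$. By the choice of $q$ we can write $q=\pi^{2N}\varepsilon$ with $\varepsilon\in\rad(A_0)$. Then
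$$\partial F=\pi^N+qw^{q-1}\partial w=\pi^N\big(1+\varepsilon w^{q-1}b\big).$$
Let $\overline R_0$ be the image of $R_0$ in $R/(F)$. By (ii) it is a finite $A_0$-algebra, so $\varepsilon$ lies in its Jacobson radical. Thus $1+\varepsilon w^{q-1}b$ is a unit of $\overline R_0$. Since $\pi$ is invertible in $A$, the claim follows. (For an $\FF_p$-algebra one can take $N=0$ and $p\mid q$, and then $\partial F=1$.)

\Step{4} Let $U'$ be the zero scheme of $F$ in $U_{\partial F}$. The morphism
$$(u_1,\dots,u_{m-1},F):U_{\partial F}\longrightarrow\A^m_S$$
has Jacobian determinant $\partial F$ with respect to $u$, so it is \'etale. By base change, $(u_1,\dots,u_{m-1})$ is an \'etale morphism $U'\to\A^{m-1}_S$. By Step 3, the zero scheme of $\varphi_1,\dots,\varphi_{m-1}$ in $U'$ is all of $Z'$. It is finite and surjective over $S$ by Step 2.
\end{proof}

\section{Relative curves}\label{sec:curves}

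To complete the proof we have to show that every framed datum can be prepared. This is true over any ring.

\begin{theorem}\label{canprepare}
Let $(U,u,\varphi)$ be a framed datum of level $m\geq1$ over $S$, with support $Z$. Then there is $g\in\sO(U)$ such that $Z\subset U_g$ and the framed datum $(U_g,u,\varphi)$ is prepared.
\end{theorem}

We first deduce the main results from this.

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}]
Finite \'etale morphisms are syntomic, which gives one direction of \ref{general}(1). For the other, Lemma \ref{redframed} gives a framed datum $(U,u,\varphi)$ of some level $m$ and an $S$-morphism $U\to X$. Apply Theorem \ref{canprepare} and Lemma \ref{lower} in turn, $m$ times each. We obtain a locally closed subscheme $S'\subset U$ which is a framed datum of level $0$. Then $S'\to X$ is a finite \'etale quasi-section.

For \ref{general}(2), write $X$ as a finite disjoint union of open and closed subschemes $X_n$ of pure relative dimension $n$. The image of $X_n$ in $S$ is open and closed, and Lemma \ref{ci} applies to $X_n$ over this image. The disjoint union of the resulting subschemes is a finite syntomic quasi-section of $X\to S$, so (1) applies. Theorem \ref{main} is a special case, by Remark \ref{examplesW}.
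\end{proof}

Theorem \ref{canprepare} rests on the following lemma. Its first step is a classical argument for freeing a linear system from base points, which goes back to Zariski \cite{zar}.

\begin{lemma}\label{curve}
Assume that $A$ is noetherian. Let $C$ be an affine $S$-scheme of finite type, and let $f\in\sO(C)$ be a nonzerodivisor such that $Z=V(f)$ is finite over $S$. Then there exist $g\in\sO(C)$ with $Z\subset C_g$ and a finite $S$-morphism $C_g\to\A^1_S$.
\end{lemma}

\begin{proof}
Choose a projective $S$-scheme $\overline C$ containing $C$ as an open subscheme. Since $Z$ is finite over $S$, it is closed in $\overline C$. It is an effective Cartier divisor on $\overline C$, with equation $f$ on $C$ and $1$ on $\overline C\setminus Z$.

\Step{1} We construct an $S$-morphism $\psi:\overline C\to\PP^1_S$ such that the preimage of the zero section is $Z$, as a set. For $n\geq1$ consider the exact sequence
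$$0\longrightarrow\sO((n-1)Z)\longrightarrow\sO(nZ)\longrightarrow\sO(nZ)|_Z\longrightarrow0 .$$
As $Z$ is affine, the maps
$$H^1(\overline C,\sO((n-1)Z))\longrightarrow H^1(\overline C,\sO(nZ))$$
are surjective. All these groups are thus quotients of the noetherian $A$-module $H^1(\overline C,\sO)$, and the maps are bijective for large $n$. Fix such an $n$. Then
$$H^0(\overline C,\sO(nZ))\longrightarrow H^0(Z,\sO(nZ)|_Z)$$
is surjective. The sheaf $\sO(nZ)|_Z$ is generated by $f^{-n}$. Hence $\sO(nZ)$ has a global section $e_1$ with no zero on $Z$. Its canonical section $e_0$ vanishes exactly on $Z$. The two sections have no common zero, and we let $\psi$ be the morphism given by $t=e_0/e_1$, where $t$ is the coordinate on $\A^1_S\subset\PP^1_S$.

\Step{2} We make $\psi$ finite over a neighbourhood of the zero section. The closed subsets $Z$ and $C\cap V(e_1)$ of the affine scheme $C$ are disjoint. After replacing $C$ by a principal open neighbourhood of $Z$, and keeping $\overline C$, we may assume that $\psi$ restricts to a regular function on $C$.

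The set $\psi(\overline C\setminus C)$ is closed in $\PP^1_S$ and does not meet the zero section. So there is $P\in A[t]$ with $P(0)=1$ which vanishes on $\psi(\overline C\setminus C)\cap\A^1_S$. Put $D=\Spec A[t,1/P]$. Then
$$\psi^{-1}(D)=C_{P(\psi)},$$
and this open set contains $Z$. The morphism $C_{P(\psi)}\to D$ is proper and affine, hence finite.

\Step{3} It now suffices to find a finite $S$-morphism $D\to\A^1_S$. Choose an integer $r>\deg P$ and put $w=t^r/P$. The equation $t^r-wP(t)=0$ shows that $t$ is integral over $A[w]$. Since $P(0)=1$, there are $c,c'\in A[t]$ with $ct^r+c'P=1$. This gives $1/P=cw+c'$. Therefore $A[t,1/P]=A[w][t]$ is finite over $A[w]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canprepare}]
The triple $(U,u,\varphi)$ is defined over a finitely generated subring of $A$, over which $u$ is still \'etale and $Z$ is still finite \cite[8.10.5, 17.7.8]{ega}. We will use only these two properties. The existence of $g$ and of a finite morphism $C_g\to\A^1_S$ is preserved by base change. So we may assume that $A$ is noetherian.

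Let $C$ be the curve of the datum. We check that $\varphi_m$ is a nonzerodivisor on $C$. It is a unit away from $Z$. Let $z\in Z$ lie over $s\in S$. The local ring $\sO_{U_s,z}$ is regular of dimension $m$, and its quotient by $\varphi_1,\dots,\varphi_m$ is artinian. So the $\varphi_i$ form a regular sequence in $\sO_{U_s,z}$. As $U$ is flat over $S$, they form a regular sequence in $\sO_{U,z}$ as well \cite[Corollary to Theorem 22.5]{mat}.

Now apply Lemma \ref{curve} with $f=\varphi_m$, and lift the resulting function $g$ from $C$ to $U$.
\end{proof}

\section{Applications and an example}\label{sec:applications}

We begin with a finite \'etale splitting principle. Its first part is proved in \cite[\S6]{gll} with a finite syntomic cover in place of a finite \'etale one.

\begin{corollary}\label{splitting}
Assume that $A$ satisfies {\rm (W)}.
\begin{enumerate}
\item Every vector bundle of constant rank on $S$ becomes a direct sum of line bundles after a finite \'etale surjective base change.
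\item Every reductive group scheme over $S$ acquires a Borel subgroup, and a maximal torus in it, after a finite \'etale surjective base change.
\end{enumerate}
\end{corollary}

\begin{proof}
The scheme of complete flags and the scheme of Borel subgroups are smooth, projective and surjective over $S$ \cite[XXII 5.8.3]{sga3}. Apply Theorem \ref{general}(2) to them. Over an affine base a flag splits, and a Borel subgroup contains a maximal torus \cite[XXVI 2.3]{sga3}.
\end{proof}

For the next two results we use the following construction. Let $B$ be a ring. By repeatedly adjoining roots of monic polynomials, we obtain a filtered colimit $B^a$ of covers of $B$ over which every monic polynomial splits into linear factors. The local rings of $B^a$ are strictly henselian, with algebraically closed residue fields. Moreover, by \cite[Tag 0GY6]{stacks},
\begin{equation}\label{aic}
H^i_{\et}(\Spec B^a,M)=0\qquad\text{for all $i>0$ and all finite abelian groups $M$.}
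\end{equation}

For connected $S$, the following statement says that $S$ is a $K(\pi,1)$. It is due to Achinger \cite{ach} for $\FF_p$-algebras, and for the rings $A_0$ and $A_0[1/p]$ with $A_0$ noetherian and henselian along $p$. His proof uses higher ramification theory.

\begin{corollary}\label{kpi1}
Assume that $A$ satisfies {\rm (W)}. Let $\sF$ be a locally constant sheaf of finite abelian groups on $S_{\et}$, and let $i>0$. Then every class $\alpha\in H^i_{\et}(S,\sF)$ vanishes after a finite \'etale surjective base change.
\end{corollary}

\begin{proof}
Choose a finite \'etale cover $B$ of $A$ such that $\sF$ is constant on each member of a finite open partition of $\Spec B$. By \eqref{aic}, $\alpha$ vanishes over $B^a$. Hence it vanishes on some finite syntomic surjective $T\to S$. Embed $T$ as a closed subscheme of $\A^N_S$. By Gabber's theorem \cite{gab2}, the henselization of $\A^N_S$ along $T$ has the same cohomology as $T$ with torsion coefficients. So $\alpha$ vanishes on an affine \'etale neighbourhood $U$ of $T$ in $\A^N_S$. Apply Theorem \ref{general}(1) to $U\to S$.
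\end{proof}

Our last application concerns finite \'etale correspondences with affine space. For curves over $\overline\FF_p$ condition (2) below always holds, and to our knowledge that case is due to Tamagawa \cite{tam2}.

\begin{corollary}\label{isogeny}
Let $k$ be an algebraically closed field of characteristic $p$, and let $S$ be a smooth connected affine $k$-variety of dimension $d\geq1$. The following are equivalent.
\begin{enumerate}
\item Some $k$-scheme $S'$ has finite \'etale surjective $k$-morphisms to both $S$ and $\A^d_k$.
\item The Chern classes $c_i(\Omega_{S/k})\in\CH^i(S)$ are torsion for all $i\geq1$.
\end{enumerate}
\end{corollary}

\begin{proof}
If (1) holds, then $\Omega_{S/k}$ becomes free on $S'$, and (2) follows from the projection formula. Assume (2). The Chern character is an isomorphism $K_0(S)_\QQ\to\CH^*(S)_\QQ$ \cite[15.2.16]{ful}. So the class $\alpha=[\Omega_{S/k}]-d$ is killed by an integer $p^en$ with $p\nmid n$.

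\Step{1} We remove the $p$-part. The absolute Frobenius of $S$ is finite, syntomic and surjective. It acts on $K_0(S)$ as the Adams operation $\psi^p$. The $\gamma$-filtration of $K_0(S)$ vanishes in degrees above $d$, and $\psi^p$ acts by $p^i$ on its $i$-th graded piece \cite[Chapters III and V]{fl}. Hence $\prod_{i=1}^d(\psi^p-p^i)$ kills $\alpha$. Put $M=\ZZ[\psi^p]\alpha$. Then $(\psi^p)^dM\subset pM$, and so $(\psi^p)^{de}\alpha$ is killed by $n$. Thus $A$ has a cover $B$ such that $n\alpha=0$ in $K_0(B)$.

\Step{2} We claim that $K_0(B^a)$ has no $l$-torsion for any prime $l\neq p$. It is enough to show that $K_1(B^a;\ZZ/l)=0$. The covers of $B$ are noetherian of dimension $d$. Their Zariski descent spectral sequences \cite[10.3]{tt} are therefore concentrated in the columns $0\leq s\leq d$. In the colimit they give a convergent spectral sequence
$$H^s_{\rm Zar}(\Spec B^a,\sK_t)\Longrightarrow K_{t-s}(B^a;\ZZ/l),$$
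where $\sK_t$ is the sheaf associated with $K_t(-;\ZZ/l)$.

The local rings of $B^a$ are henselian $k$-algebras with algebraically closed residue fields. By the rigidity theorems of Gabber \cite{gab1} and Suslin \cite{sus2}, for $t\geq1$ the sheaf $\sK_t$ is constant with finite value $K_t(k;\ZZ/l)$. This value is $0$ for $t=1$. Since the local rings are strictly henselian, the Zariski cohomology of a constant sheaf agrees with its \'etale cohomology. By \eqref{aic}, all terms with $t-s=1$ vanish, which proves the claim.

It follows that $\alpha$ vanishes on a finite syntomic surjective $T\to S$. The pullback of $\Omega_{S/k}$ to $T$ is then stably free of rank $d=\dim T$. It is free by Suslin's cancellation theorem for modules of rank $d$ over $d$-dimensional affine algebras over an algebraically closed field \cite{sus1}.

\Step{3} Let $x_1,\dots,x_N$ generate the $k$-algebra $A$. Let $X\subset\A^{dN}_S$ be the open set of points $(b_{ij})$ at which the forms
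$$\omega_i=\sum_{j=1}^Nb_{ij}^p\,dx_j,\qquad1\leq i\leq d,$$
are a basis of the pullback of $\Omega_{S/k}$. Over $T$ there is a basis of the form $\sum_ja_{ij}\,dx_j$. Adjoining $p$-th roots of the $a_{ij}$ gives a finite syntomic quasi-section of $X\to S$. By Theorem \ref{general}(1) there is a finite \'etale quasi-section $S'\to X$.

On $S'$ the functions $z_i=\sum_jb_{ij}^px_j$ satisfy $dz_i=\omega_i$. So $(z_1,\dots,z_d):S'\to\A^d_k$ is \'etale. An affine $k$-scheme with an \'etale map to $\A^d_k$ also has a finite \'etale one \cite[5.2.1]{ach}. Such a map is surjective because $S'$ is non-empty.
\end{proof}

It remains to justify Remark \ref{sharp}.

\begin{example}\label{counter}
Let $k$ be an algebraically closed field. Let $S$ be the complement of the incidence divisor in the product of $\PP^2_k$ and its dual. It is affine, and it is an $\A^2$-bundle over $\PP^2_k$. Thus $\CH^*(S)=\ZZ[h]/(h^3)$. Let $E$ be the pullback of the tangent bundle of $\PP^2_k$, and let $X=\PP(E)$. The total Chern class $1+3h+3h^2$ of $E$ is not a product of two linear factors. Hence $X\to S$ has no section.

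If $k=\mathbb C$, then $S$ is simply connected, so $X\to S$ has no finite \'etale quasi-section. The same argument applies to the projectivized tangent bundle over the non-affine base $\PP^2_k$, in any characteristic.

Now let $k$ have odd characteristic. Suppose that a closed subscheme $T\subset X$ is finite \'etale of degree $n\geq1$ over $S$. Then $n\geq2$, since there is no section. Put $K=c_1(\Omega_{X/S})$. The ring $\CH^*(X)_\QQ$ is free over $\CH^*(S)_\QQ$ with basis $1,K$, and
$$K^2=c_1(E)^2-4c_2(E)=-3h^2 .$$
Write $[T]=-\frac n2K+ah$ with $a\in\QQ$. The normal bundle of $T$ is the restriction of the relative tangent bundle, so
$$0=[T]\cdot([T]+K)=a(1-n)\,hK+\Big(a^2-\tfrac34n(n-2)\Big)h^2 .$$
This forces $a=0$ and $n=2$. But $H^1_{\et}(S,\ZZ/2)=H^1_{\et}(\PP^2_k,\ZZ/2)=0$. So $T\to S$ splits and gives a section, which is a contradiction. Hence the finite \'etale quasi-sections provided by Theorem \ref{main} for this $X$ are never closed immersions.
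\end{example}

\end{document}
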